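# Finite-rank minimal systems and the boundary of the free factor complex have hyperfinite classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that conjugacy of minimal Cantor systems of finite topological rank is Borel bireducible with $E_0$. So is equivalence of properly ordered Bratteli diagrams of finite rank, which answers a question of Kaya. Both results follow from a theorem on flow equivalence of minimal subshifts with finitely many special rays. The same theorem shows that the action of $\mathrm{Out}(F_N)$ on the Gromov boundary of the free factor complex is hyperfinite.

## 1. Introduction

A Borel equivalence relation is *countable* if its classes are countable. It is *hyperfinite* if it is an increasing union of Borel equivalence relations with finite classes. We write $E_0$ for eventual equality of binary sequences.

### Previous results

Conjugacy of subshifts is a universal countable Borel equivalence relation (Clemens [4]). Conjugacy of minimal Cantor systems is complete analytic [6]. The complexity of conjugacy of minimal subshifts is an open problem of Gao, Jackson and Seward [14].

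The minimal Cantor systems of *finite topological rank* are those with a Bratteli–Vershik model having boundedly many vertices per level. They include all infinite minimal subshifts whose complexity satisfies $\liminf p(n)/n<\infty$ [9]. Each is an odometer or a subshift [12], so their conjugacy relation reduces to a countable Borel equivalence relation. Kaya noted the corresponding bound for ordered diagrams and asked [22, Open question 1]:

> What is the Borel complexity of equivalence of properly ordered Bratteli diagrams of finite rank?

Hyperfiniteness of conjugacy was known for several special families:

- rank-one subshifts (Gao and Hill [13]);
- Toeplitz subshifts with growing blocks (Kaya [23], extending Sabok and Tsankov [27]);
- Toeplitz subshifts of topological rank 2 (Gao, Li, Peng and Sun [16]).

To my knowledge it was open for general systems of rank 2, for Toeplitz subshifts of rank 3, and for minimal subshifts of linear complexity. Orbit equivalence, by contrast, is not reducible to $E_0$ in any rank at least 4 [17].

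There is a parallel problem in geometric group theory. Przytycki and Sabok [25] proved that mapping class groups act hyperfinitely on boundaries of curve graphs. For the action of $\mathrm{Out}(F_N)$ on the boundary of the free factor complex, the best result I know is Borel amenability ([2] and [18, Proposition 7.2]). For each measure, this gives hyperfiniteness only off a null set.

### New results

Throughout, minimal subshifts are assumed infinite.

**Theorem A.** *Each of the following is Borel bireducible with $E_0$:*

1. *conjugacy of minimal Cantor systems of finite topological rank;*
2. *conjugacy, flip conjugacy, and flow equivalence of minimal subshifts of finite topological rank;*
3. *equivalence of properly ordered Bratteli diagrams of finite rank.*

For a point $z$ of a subshift $X$, call $z^+=z_0z_1\cdots$ a *right ray* and $z^-=\cdots z_{-2}z_{-1}$ a *left ray* of $X$. A right ray $u$ is *left special* if $au$ is a right ray for at least two letters $a$. *Right special* left rays are defined symmetrically. Call $X$ *finitely branching* if it has finitely many special rays of each kind.

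**Theorem B.** *Flow equivalence of finitely branching minimal subshifts is hyperfinite. So are flow equivalence up to reversal, conjugacy, and flip conjugacy.*

**Theorem C.** *For $N\ge3$, the orbit equivalence relation of $\mathrm{Out}(F_N)$ on the Gromov boundary of the free factor complex is hyperfinite.*

We do not settle the problem for arbitrary minimal subshifts.

### The method

The starting point is Dolce and Perrin's proof that eventually dendric shifts are closed under conjugacy [7]. Their idea is that the extensions of long special words are governed by finitely many finite trees, one for each asymptotic class.

A recoding can change the order in which the branches of such a tree separate, but only finitely many orders are possible. We show that a recoding which preserves these orders eventually preserves the chain of prefix cylinders of a suitable point *exactly*. It then preserves the tail of the point's sequence of derived sequences, in the sense of Durand [10]. Each equivalence class therefore splits into finitely many tail equivalence classes, and this gives hyperfiniteness.

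Finiteness of asymptotic classes was used earlier to classify substitution tiling spaces [1] and to bound automorphism groups [8]. Comparison with tail equivalence up to finite index is a familiar strategy for boundary actions; see for example [25].

## 2. Preliminaries

### 2.1 Borel equivalence relations

We abbreviate "countable Borel equivalence relation" to CBER. Two sequences $(u_k),(v_k)$ in a standard Borel space are *tail equivalent* if there are $i,j$ with $u_{i+k}=v_{j+k}$ for all $k\ge0$. We use the following facts.

- **(H1)** A CBER is hyperfinite if and only if it is Borel reducible to $E_0$. Borel subequivalence relations of hyperfinite relations are hyperfinite [11].
- **(H2)** A CBER that is Borel reducible to tail equivalence is hyperfinite [11, Theorems 5.1 and 8.1].
- **(H3)** If $E'\subseteq E$ are CBERs, $E'$ is hyperfinite, and every $E$-class contains finitely many $E'$-classes, then $E$ is hyperfinite [21, Proposition 1.3(vii)].
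- **(H4)** $E_0$ reduces to every nonsmooth CBER. A CBER containing a nonsmooth CBER is nonsmooth (see [11, 21]).

### 2.2 Special rays

Alphabets are finite subsets of $\mathbb N$. We write $\sigma$ for the shift and $O(z)$ for the orbit of $z$. A minimal subshift contains no periodic point, so none of its rays is eventually periodic. Hence:

> **(A)** Distinct points of one orbit have distinct right rays and distinct left rays.

We say that some orbits *share a left ray* if they contain points with the same left ray, and similarly for right rays.

**Lemma 1.** *A finitely branching minimal subshift contains only finitely many points $z$ with $z^+$ left special. Only finitely many of its orbits share a right ray with another orbit. The symmetric statements also hold.*

*Proof.* Fix a right ray $u$. The finite words $v$ such that $vu$ is a right ray form a locally finite rooted tree, in which the children of $v$ have the form $av$. The vertex $v$ has several children exactly when $vu$ is left special. The rays $vu$ are pairwise distinct, because $u$ is not eventually periodic. So the tree has finitely many branching vertices, and therefore finitely many infinite branches. Thus only finitely many points $z$ have $z^+=u$, which proves the first claim.

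If $z\ne z'$ have the same right ray, shift them so that their last disagreement is at $-1$. Their common right ray is then left special. This proves the second claim. ∎

### 2.3 Kakutani maps

Let $U$ be a nonempty clopen subset of a minimal subshift $X$. For $z\in U$, let $\rho_U(z)\ge1$ be the first return time to $U$. Define the return map and the return word by
$$\sigma_U(z)=\sigma^{\rho_U(z)}z,\qquad r_U(z)=z_{[0,\rho_U(z))}.$$
The functions $\rho_U$ and $r_U$ are locally constant, and $\sigma_U$ is a minimal homeomorphism of $U$.

A *Kakutani map* from $X$ to a minimal subshift $Y$ is a conjugacy $h:(U,\sigma_U)\to(V,\sigma_V)$, where $U\subseteq X$ and $V\subseteq Y$ are nonempty and clopen. The subshifts are *flow equivalent* if such a map exists. This agrees with the definition by suspension flows [24].

A Kakutani map $h$ induces a bijection $h_*$ from the orbits of $X$ to those of $Y$. Its inverse and its restrictions to nonempty clopen sets are Kakutani maps.

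The induced bijections can be composed. Let $g$ be a Kakutani map with domain $V'\subseteq Y$, and choose $k$ with $V\cap\sigma^{-k}V'\neq\emptyset$. Then $g\sigma^kh$, restricted to $h^{-1}(V\cap\sigma^{-k}V')$, is a Kakutani map inducing $g_*h_*$.

The *local rule* of $h$ is the function $w$ on $X$ given by $w(z)=r_V(hz)$ for $z\in U$, and by the empty word for $z\notin U$. For $z\in U$ we have
$$h(z)=\cdots w(\sigma^{-2}z)\,w(\sigma^{-1}z)\,.\,w(z)\,w(\sigma z)\cdots.\tag{1}$$
Call $R$ a *radius* of $h$ if the local rules of both $h$ and $h^{-1}$ depend only on the coordinates in $[-R,R]$. A radius exists by compactness.

Put $\alpha(z,p)=\sum_{0\le i<p}|w(\sigma^iz)|$, which tends to infinity with $p$. Formula (1) gives the following for $p\geq0$.

> **(L1)** If $z,\sigma^pz\in U$, then $h(\sigma^pz)=\sigma^{\alpha(z,p)}h(z)$.
>
> **(L2)** If $z,z'\in U$ agree on $[-R,p+R]$, then $\alpha(z,p)=\alpha(z',p)$, and $hz,hz'$ agree on $[0,\alpha(z,p))$. Moreover, $\sigma^pz\in U$ if and only if $\sigma^pz'\in U$.

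The bijection $h_*$ preserves the sharing of left rays. Indeed, orbits sharing a left ray have representatives in $U$ that agree on $(-\infty,R]$, and by (1) their images agree on $(-\infty,0)$. The same argument applies to right rays.

### 2.4 Forks

Two points are *left asymptotic* if they agree at all sufficiently negative coordinates. For distinct left asymptotic points $a,b$, put
$$\operatorname{sep}(a,b)=\min\{i:a_i\ne b_i\}.$$

A *fork* of $X$ is a triple $(O,O',O'')$ of orbits sharing a left ray, with $O'\ne O$ and $O''\ne O$. We allow $O'=O''$. Given $a\in O$, by (A) there are unique $b\in O'$ and $c\in O''$ left asymptotic to $a$. The fork is *ordered* if
$$\operatorname{sep}(a,b)\le\operatorname{sep}(a,c).$$
This does not depend on the choice of $a$.

By Lemma 1, a finitely branching minimal subshift has finitely many forks. A Kakutani map $h$ from $X$ to $Y$ induces a bijection between their forks. Call $h$ *monotone* if, for every fork $f$ of $X$, the fork $h_*f$ is ordered exactly when $f$ is. The inverse of a monotone map is monotone.

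## 3. Monotone maps preserve derived sequences

Let $x$ be a point of a minimal subshift $X$, and let $C$ be a clopen set containing $x$. Consider the sequence of return words $(r_C(\sigma_C^jx))_{j\in\mathbb Z}$. Rename its finitely many values $0,1,2,\dots$ in order of first appearance at $j=0,1,2,\dots$. The result is the *derived sequence* $d(x,C)\in\mathbb N^{\mathbb Z}$.

A point of $C$ is recovered by concatenating its return words. Therefore:

> **(D)** $(C,\sigma_C)$ is conjugate to the orbit closure of $d(x,C)$, by a conjugacy sending $x$ to $d(x,C)$.

Let
$$C_n(x)=\{z\in X:z_{[0,n)}=x_{[0,n)}\}.$$
Every nonempty open set contains two points of one orbit, so by (A) it contains a point $z$ with $z^+\ne x^+$. Hence the sets $C_n(x)$ do not stabilize. List the distinct ones as
$$D_0(x)\supsetneq D_1(x)\supsetneq\cdots,$$
and call this the *chain* of $x$. Define
$$\Phi(x)=\big(d(x,D_k(x))\big)_{k\ge0}.$$

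Call $x$ *tame* if $(\sigma^jx)^+$ is not left special for any $j\ge1$.

**Lemma 2.** *Let $x$ be tame and $k\ge0$. Then $C_n(\sigma^kx)=\sigma^kC_{n+k}(x)$ for all large $n$. Moreover, $\Phi(x)$ and $\Phi(\sigma^kx)$ are tail equivalent.*

*Proof.* The inclusion $\supseteq$ always holds. By tameness, each ray $(\sigma^jx)^+$ with $1\le j\le k$ has only one left extension by a letter. So $\bigcap_nC_n(\sigma^kx)$ lies in the open set $\{z:z_{[-k,0)}=x_{[0,k)}\}$. By compactness, so does $C_n(\sigma^kx)$ for large $n$. This gives the other inclusion.

Thus $\sigma^k$ maps a tail of the chain of $x$ onto a tail of the chain of $\sigma^kx$. Let $C=C_{n+k}(x)$ and $u=x_{[0,k)}$. For $z\in C$,
$$r_C(z)\,u=u\,r_{\sigma^kC}(\sigma^kz).$$
The two return words determine each other, so $d(x,C)=d(\sigma^kx,\sigma^kC)$. ∎

The next proposition is the main step.

**Proposition 3.** *Let $X,Y$ be minimal subshifts with tame points $x\in X$ and $y\in Y$. Suppose a monotone Kakutani map $h:U\to V$ satisfies $h_*O(x)=O(y)$. Then $\Phi(x)$ and $\Phi(y)$ are tail equivalent.*

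*Proof.* **Step 1: normalization.** Let $R$ be a radius of $h$. Following the return maps forward, we find $k,l\ge R$ with $\sigma^kx\in U$ and $h(\sigma^kx)=\sigma^ly$. By Lemma 2 we may replace $x,y$ by $\sigma^kx,\sigma^ly$. Now $h(x)=y$, and the first part of Lemma 2 gives $n_0>R$ such that
$$
\begin{aligned}
C_{n_0}(x)&\subseteq\{z\in X:z_{[-R,R]}=x_{[-R,R]}\}\subseteq U,\\
C_{n_0}(y)&\subseteq\{z\in Y:z_{[-R,R]}=y_{[-R,R]}\}\subseteq V.
\end{aligned}\tag{2}
$$
For $n\ge n_0$, every point of $C_n(x)$ agrees with $x$ on $[-R,n)$. By (L2), applied to $h$ and to $h^{-1}$, for every $m$ and all large $n$ we have
$$h(C_n(x))\subseteq C_m(y),\qquad h^{-1}(C_n(y))\subseteq C_m(x).\tag{3}$$

For $z\in X$, let $s(z)\in\mathbb N\cup\{\infty\}$ be the length of the longest common prefix of $z^+$ and $x^+$. Define $t$ on $Y$ in the same way, using $y^+$. By (3), $s(z)=\infty$ implies $t(hz)=\infty$.

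**Step 2: $h$ eventually preserves the order of departure from $x$.** We claim that there is $n_1\ge n_0$ such that, for all $z,z'\in C_{n_1}(x)$,
$$s(z)\le s(z')\ \Longrightarrow\ t(hz)\le t(hz').\tag{4}$$

Suppose not. Then for each $i\ge n_0$ there are $z^i,\tilde z^i\in C_i(x)$ with
$$s(z^i)\le s(\tilde z^i),\qquad t(h\tilde z^i)<t(hz^i).$$
Since $t(h\tilde z^i)$ is finite, so is $s(\tilde z^i)$, and hence so is $s(z^i)$.

Let $p_i$ be the largest integer such that $p_i+R<s(z^i)$ and $\sigma^{p_i}x\in U$. Then $p_i\geq 0$ and
$$R<s(z^i)-p_i\le R+\max\rho_U.$$
In particular, $p_i$ and $q_i:=\alpha(x,p_i)$ tend to infinity.

The points $x,z^i,\tilde z^i$ agree on $[-R,p_i+R]$. By (L2), the points $y,hz^i,h\tilde z^i$ agree on $[0,q_i)$, and the points
$$a^i=\sigma^{p_i}x,\qquad b^i=\sigma^{p_i}z^i,\qquad c^i=\sigma^{p_i}\tilde z^i$$
belong to $U$. By (L1),
$$ha^i=\sigma^{q_i}y,\qquad hb^i=\sigma^{q_i}hz^i,\qquad hc^i=\sigma^{q_i}h\tilde z^i.$$

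Pass to a subsequence along which $s(z^i)-p_i$ is a constant $e$ and $(a^i,b^i,c^i)$ converges to some $(a,b,c)\in U^3$. Then $a,b,c$ agree on $(-\infty,e)$, and $a_e\neq b_e$. By continuity, $ha,hb,hc$ agree on $(-\infty,0)$.

Since $h$ is injective, $e'=\operatorname{sep}(ha,hb)$ is finite. For large $i$, the points $ha^i$ and $hb^i$ differ at $e'$. Therefore
$$q_i\le t(h\tilde z^i)<t(hz^i)\le q_i+e'.$$
So $ha^i$ and $hc^i$ differ somewhere in the fixed interval $[0,e')$, and the same is true of $ha$ and $hc$. In particular $c\ne a$. We have obtained
$$\operatorname{sep}(a,b)=e\le\operatorname{sep}(a,c),\qquad \operatorname{sep}(ha,hb)=e'>\operatorname{sep}(ha,hc).$$
By (A), neither $b$ nor $c$ lies in $O(a)$. Thus $(O(a),O(b),O(c))$ is an ordered fork whose image is not ordered. This contradicts monotonicity and proves (4).

**Step 3: $h$ matches the tails of the chains.** For $m\ge n_0$, put $K=h^{-1}(C_m(y))$ and $n=\min_Ks$. This minimum is finite because $K$ is nonempty and open. By (3), $n\ge n_1$ when $m$ is large.

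Clearly $K\subseteq C_n(x)$. Choose $z\in K$ with $s(z)=n$. For every $z'\in C_n(x)$, (4) gives $t(hz')\ge t(hz)\ge m$, so $z'\in K$. Hence $K=C_n(x)$.

Thus $h^{-1}$ maps all but finitely many members of the chain of $y$ into the chain of $x$. By symmetry, $h$ maps all but finitely many members of the chain of $x$ into the chain of $y$. So $h$ gives an inclusion-preserving bijection between cofinite subsets of the two chains. It follows that there are $i,j$ with
$$h(D_{i+k}(x))=D_{j+k}(y)\qquad\text{for all }k\ge0.$$

**Step 4: $h$ matches return words.** Let $C=D_{i+k}(x)$ and $C'=h(C)$, with $k$ so large that $C\subseteq C_{n_0}(x)$ and $C'\subseteq C_{n_0}(y)$. The map $h$ conjugates $\sigma_C$ to $\sigma_{C'}$. For $z\in C$ and $\rho=\rho_C(z)$, formula (1) and (L1) give
$$r_{C'}(hz)=w(z)w(\sigma z)\cdots w(\sigma^{\rho-1}z).$$
This word is determined by $z_{[-R,\rho+R]}$. Applying (2) to $z$ and to $\sigma^\rho z$, we get
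$$z_{[-R,\rho+R]}=x_{[-R,0)}\;r_C(z)\;x_{[0,R]}.$$
So $r_C(z)$ determines $r_{C'}(hz)$. The converse holds by symmetry. Since $h(x)=y$, we conclude that $d(x,C)=d(y,C')$. This holds for all large $k$, which proves the proposition. ∎

## 4. Proof of Theorem B

Minimal subshifts form a standard Borel space $\mathcal M$, as a Borel subset of the space of compact subsets of $\mathbb N^{\mathbb Z}$. The two sets of special rays are compact and depend in a Borel way on the subshift. Finiteness of a compact set is a Borel condition. So the finitely branching minimal subshifts form a Borel set $\mathcal B\subseteq\mathcal M$.

Let $\mathcal P$ be the Borel set of sequences $x$ whose orbit closure $X_x$ belongs to $\mathcal B$. For $x,y\in\mathcal P$, write $x\approx y$ if some Kakutani map $h$ from $X_x$ to $X_y$ has $h_*O(x)=O(y)$. By §2.3, this is an equivalence relation.

**Theorem 4.** *The relation $\approx$ is a hyperfinite CBER.*

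*Proof.* Local rules are finite tables, so there are countably many. We have $x\approx y$ if and only if there are two tables $w,w'$ and integers $k,l$ with the following properties. Here $U\subseteq X_x$ and $V\subseteq X_y$ are the sets on which $w$ and $w'$ give nonempty words.

- $\sigma^kx\in U$ and $\sigma^ly\in V$.
- For every $j\in\mathbb Z$, formula (1) for $w$ sends $\sigma_U^j\sigma^kx$ to $\sigma_V^j\sigma^ly$, and formula (1) for $w'$ sends it back.

These conditions are clearly necessary. They are sufficient because the two formulas define continuous maps on $U$ and $V$, and the two orbits are dense. The conditions are Borel, and $y$ is determined by $x,w,k,l$. So $\approx$ is a CBER.

Let $\mathcal T\subseteq\mathcal P$ be the Borel set of tame points. By Lemma 1, every $x\in\mathcal P$ has a least $k\ge0$ with $\sigma^kx\in\mathcal T$. This gives a Borel reduction of $\approx$ to its restriction to $\mathcal T$. By (H1), it suffices to treat that restriction.

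For $x,y\in\mathcal T$, write $x\approx_0y$ if $\Phi(x)$ and $\Phi(y)$ are tail equivalent. The map $\Phi$ is Borel. By (D), $x\approx_0y$ implies $x\approx y$. Thus $\approx_0$ is a CBER, and it is hyperfinite by (H2).

Fix $x\in\mathcal T$. For each $y\in\mathcal T$ with $x\approx y$, choose a Kakutani map $h_y$ witnessing this, and put
$$\tau(y)=\{f: f\text{ is a fork of }X_x\text{ and }(h_y)_*f\text{ is ordered}\}.$$
Since $X_x$ has finitely many forks, $\tau$ takes finitely many values.

Suppose $\tau(y)=\tau(y')$. By §2.3, some Kakutani map from $X_y$ to $X_{y'}$ induces $(h_{y'})_*(h_y)_*^{-1}$. This map is monotone and sends $O(y)$ to $O(y')$. Proposition 3 gives $y\approx_0y'$.

So every $\approx$-class in $\mathcal T$ contains finitely many $\approx_0$-classes, and (H3) finishes the proof. The maps $h_y$ serve only to count classes and need not be chosen in a Borel way. ∎

*Proof of Theorem B.* Every $X\in\mathcal B$ has a left special ray. Indeed, an infinite subshift has left special words of every length, and we can pass to a limit. By Lemma 1 and the Lusin–Novikov theorem, there is a Borel choice of a point $x_X\in X$ with $x_X^+$ left special.

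The subshifts flow equivalent to $X$ are exactly the $X_y$ with $y\approx x_X$, within $\mathcal B$. By Lusin–Novikov again, flow equivalence on $\mathcal B$ is a CBER. Its subrelation
$$X\mathrel{E'}Y\iff x_X\approx x_Y$$
is hyperfinite by Theorem 4 and (H1).

Fix $X\in\mathcal B$. For each $Y\in\mathcal B$ flow equivalent to $X$, choose a Kakutani map $g_Y$ from $Y$ to $X$. By (A), $O(x_Y)$ shares a right ray with another orbit. Hence so does $(g_Y)_*O(x_Y)$. By Lemma 1, $X$ has finitely many such orbits. If $Y$ and $Y'$ give the same orbit, then $x_Y\approx x_{Y'}$.

Thus each flow equivalence class contains finitely many $E'$-classes, and flow equivalence is hyperfinite by (H3).

Reversal preserves $\mathcal B$ and respects flow equivalence. Allowing it therefore joins at most two classes, and (H3) applies again. Conjugacy and flip conjugacy are Borel subrelations of the resulting relation, so they are hyperfinite by (H1). ∎

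## 5. Proof of Theorem A

Properly ordered diagrams are understood to be simple, with infinite path space. We use four published results.

- Two properly ordered diagrams are equivalent if and only if their Vershik systems, pointed at the minimal paths, are conjugate as pointed systems (Herman, Putnam and Skau [20]).
- A minimal Cantor system of finite topological rank is conjugate to an odometer or to a subshift (Downarowicz and Maass [12]).
- Having finite topological rank is a Borel condition (Gao and Li [15, Corollary 3.4]).
- Let $W$ be a finite set of nonempty words, the shortest of length $m$. There is a set $B$ of at most $122|W|^7$ words with the following property. If $z,z'$ are shifts of bi-infinite concatenations of words of $W$, with $z^-=z'^-$ and $z_0\ne z'_0$, then $z_{[-m,0)}\in B$ (Espinoza and Maass [28, Theorem 1.2]).

As observed in [28], the last result implies that a minimal subshift $X$ of rank at most $K$ is finitely branching. We recall the argument. At a deep level of a Bratteli–Vershik model, the Kakutani–Rokhlin partition refines the partition by the letter $z_0$. Each of the at most $K$ towers then spells a word, and every point is a shifted concatenation of these words. The least height tends to infinity with the level. Hence $X$ has at most $122K^7$ right special rays. Reversing the words gives the same bound for left special rays.

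**Upper bounds.** Theorem B gives the upper bound in (2).

For (1) and (3), enumerate the finite clopen partitions of the Cantor set, or of the path space. A partition generates if every clopen set is a union of atoms of a finite join of its translates. This is a Borel condition on the system.

If a generating partition exists, code the system using the first one. This assigns, in a Borel way, a conjugate subshift in $\mathcal B$. In case (3) it also assigns a point of $\mathcal P$, namely the name of the minimal path. Conjugacy on $\mathcal B$ is hyperfinite by Theorem B. Pointed conjugacy on $\mathcal P$ is a Borel subrelation of $\approx$, so it is hyperfinite by Theorem 4.

If no generating partition exists, the system is an odometer. Consider the set of $q$ for which it cyclically permutes some clopen partition with $q$ pieces. This is a Borel complete invariant for conjugacy. It is also complete for pointed conjugacy, since the translations of an odometer act transitively.

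So (1) and (3) both reduce to the disjoint sum of $E_0$ and equality on $2^{\mathbb N}$. This sum is hyperfinite and therefore reduces to $E_0$.

**Lower bounds.** Conjugacy of Toeplitz subshifts of topological rank 2 is not smooth [16]. With (H4), this gives the lower bounds in (1) and (2).

For (3), let $X$ be the Fibonacci subshift. Conjugacy of the pointed systems $(X,\sigma,x)$ defines a CBER on $X$. It contains the orbit relation of $\sigma$, which is nonsmooth because $X$ carries a nonatomic ergodic invariant measure. By (H4), $E_0$ reduces to it.

For $x\in X$, take the Kakutani–Rokhlin partition with base $\{z:z_{[-n,n]}=x_{[-n,n]}\}$ and one tower for each return word. There are two towers, since every factor of a Sturmian shift has two return words (see [7, Theorem 7.3]). These partitions are nested and generate the topology, and their bases decrease to $\{x\}$. The construction of [20] turns them into a properly ordered diagram of rank 2 representing $(X,\sigma,x)$. This diagram depends in a Borel way on $x$, so $E_0$ reduces to (3). ∎

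## 6. Proof of Theorem C

### 6.1 Automorphisms induce flow equivalences

Fix a basis of $F=F_N$. Let $\partial^2F$ be the space of ordered pairs of distinct points of $\partial F$, viewed as oriented lines in the Cayley tree. The lines through $1$ form a compact open set $\Sigma$. Reading edge labels identifies $\Sigma$ with the subshift of reduced bi-infinite words.

Each $F$-orbit of lines meets $\Sigma$ in exactly one shift orbit, and
$$\sigma^nz=(z_{[0,n)})^{-1}\cdot z\qquad(n\ge0).$$
So $X\mapsto FX$ identifies subshifts of $\Sigma$ with closed $F$-invariant subsets of $\partial^2F$. Consequently $\mathrm{Out}(F)$ acts on the minimal subshifts of $\Sigma$, by $\varphi\cdot X=\varphi(FX)\cap\Sigma$.

Let $\iota$ reverse the orientation of lines. Up to renaming letters, $\iota X$ is the reversal of $X$.

**Lemma 5.** *If $X\subseteq\Sigma$ is a minimal subshift and $\varphi\in\mathrm{Aut}(F)$, then $X$ and $Y=\varphi\cdot X$ are flow equivalent.*

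*Proof.* After composing $\varphi$ with an inner automorphism, we may assume that the clopen subset $U_0=X\cap\varphi^{-1}(\Sigma)$ of $X$ is nonempty.

The map $\varphi$ extends to a homeomorphism of the compact space $F\cup\partial F$. By uniform continuity there is $n_0$ such that, for all $z\in\Sigma$ and $n\ge n_0$, the reduced words $\varphi(z_{[0,n)})$ and $\varphi(z^+)$ have the same first letter. Since $X$ has no periodic points, we can choose a nonempty clopen $U\subseteq U_0$ with $\rho_U\ge n_0$.

The restriction $h=\varphi|_U$ is a homeomorphism onto a clopen set $V\subseteq Y$. Two points of $U$ lie in the same shift orbit if and only if their images do.

Suppose $z,\sigma^nz\in U$ with $n>0$, and put $g=\varphi(z_{[0,n)})$. Then $h(\sigma^nz)=g^{-1}\cdot h(z)$. This line passes through $1$, so $g$ is a vertex of the line $h(z)$. Since $n\geq n_0$, the word $g$ has the same first letter as $h(z)^+$, so $g$ lies on the positive half of the line. Hence $h(\sigma^nz)=\sigma^mh(z)$ for some $m>0$.

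Thus $h$ maps the visits of each orbit to $U$ bijectively, and in order, onto the visits of an orbit to $V$. It therefore conjugates $\sigma_U$ to $\sigma_V$. ∎

### 6.2 Arational trees

A *lamination* is a nonempty closed subset of $\partial^2F$ invariant under $F$ and $\iota$. Let $T$ be a tree in the boundary of Outer space, with translation length function $\ell_T$. Its dual lamination is
$$L(T)=\bigcap_{\varepsilon>0}\overline{\{(g^{-\infty},g^{\infty}):g\neq1,\ \ell_T(g)<\varepsilon\}}.$$

The tree $T$ is *arational* if every nontrivial proper free factor acts freely and discretely on its minimal subtree. Equivalently, $\ell_T$ is bounded away from zero on the nontrivial elements of each such factor. So the set $\mathcal{AT}$ of arational trees is Borel.

Write $\partial\mathcal{FF}$ for the Gromov boundary of the free factor complex, which is a Polish space. We use the following results.

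- **(T1)** There is a continuous equivariant surjection $\pi:\mathcal{AT}\to\partial\mathcal{FF}$, with $\pi(T)=\pi(T')$ if and only if $L(T)=L(T')$ (Bestvina and Reynolds [3, Theorem 1.1]; Hamenstädt [19]).
- **(T2)** An arational tree has dense orbits. Either the action is free, or the tree is dual to an arational measured geodesic lamination on a surface with one boundary component (Reynolds [26]; see [3, §4]).
- **(T3)** For arational $T$, the third Cantor–Bendixson derivative $\Lambda(T)$ of $L(T)$ is a minimal lamination without periodic leaves. In the surface case it is the lift of the geodesic lamination. If $\Lambda(T)\subseteq L(T')$, then $L(T)=L(T')$ [3, Proposition 4.2 and its proof, Corollary 4.3].
- **(T4)** Let $T$ be free with dense orbits. There is an equivariant map $\mathcal Q$ on $\partial F$ such that $L(T)$ consists of the pairs of distinct points with equal images. The sum of $\max(0,|\mathcal Q^{-1}(P)|-2)$ over the $F$-orbits of points $P$ is at most $2N-2$ (Coulbois and Hilion [5, Theorem 5.3]).

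Let $T$ be arational, and choose a minimal subshift $X_T\subseteq\Lambda(T)\cap\Sigma$. By (T3), $\Lambda(T)=FX_T\cup F\iota X_T$. An infinite minimal subshift has no isolated points, so if it lies in $L(T)$ then it lies in $\Lambda(T)$. Thus $X_T$ and $\iota X_T$ are the only infinite minimal subshifts in $L(T)\cap\Sigma$.

**Lemma 6.** *The subshift $X_T$ is finitely branching.*

*Proof.* We first show that there are finitely many $F$-orbits of triples $(\xi,\xi',\eta)$ of distinct points with $(\xi,\eta),(\xi',\eta)\in\Lambda(T)$.

In the free case, the three points have the same image under $\mathcal Q$, so this follows from (T4).

In the surface case, the two leaves have a common endpoint. The transverse measure between them is zero, because it is carried by arbitrarily short arcs and the measure has no atoms. So no leaf lies between them, and they bound a spike of a complementary region. A geodesic lamination on a compact hyperbolic surface has finitely many such spikes.

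A left special ray $\eta$ of $X_T$ gives such a triple, whose tripod has centre $1$. The $F$-orbit of the triple determines $\eta$, as the label of the path from the centre to the third point. So there are finitely many left special rays. Applying this to $\iota X_T$ handles right special rays. ∎

*Proof of Theorem C.* Fix a Borel linear order on $\mathcal M$. For $\beta=\pi(T)$, let $\psi(\beta)$ be the smaller of $X_T$ and $\iota X_T$. By (T1) and Lemma 6, this defines a map $\psi:\partial\mathcal{FF}\to\mathcal B$. It is injective by (T3) and (T1).

We check that $\psi$ is Borel. For a minimal subshift $X\subseteq\Sigma$, the inclusion $X\subseteq L(T)$ says the following: for every word $v$ of $X$ and every rational $\varepsilon>0$, some cyclically reduced $g$ with $\ell_T(g)<\varepsilon$ has a power containing $v$. This is a Borel condition on $(X,T)$. The graph of $\psi$ is
$$\{(\beta,X):X\le\iota X\text{ and there is }T\in\mathcal{AT}\text{ with }\pi(T)=\beta,\ X\subseteq L(T)\}.$$
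This set is analytic, and a function between standard Borel spaces with analytic graph is Borel.

Pull back flow equivalence up to reversal along $\psi$. Since $\psi$ is injective and Borel, the result is a CBER. It is hyperfinite by Theorem B and (H1). By equivariance and Lemma 5, it contains the orbit relation of $\mathrm{Out}(F)$. That relation is therefore hyperfinite by (H1). ∎
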